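\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algpseudocode}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\alg}{\mathrm{ALG}}
\newcommand{\lp}{\mathrm{LP}}

\title{The Optimal Competitive Ratio for Online Matching with\\ Stochastic Rewards and Identical Probabilities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Mehta and Panigrahi (FOCS, 2012) introduced online matching with stochastic rewards. They asked how well an online algorithm can compete with the natural LP benchmark when all edges have the same success probability. The best previous bounds were $0.576$ for vanishing probabilities, $0.572$ without that assumption, and an upper bound of $0.594$. We show that the optimal competitive ratio is exactly
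\[
\Gamma=1-\Big(1-\frac1e\Big)\,e^{-\frac{e-2}{e-1}}=0.5838\ldots
\]
It is attained by a variant of Perturbed Greedy in which a resource loses its random priority after about one unit of unsuccessful load. The guarantee holds with arbitrary vertex weights, and each resource may have its own success probability, of any size. Through a reduction, we show that $\Gamma$ is also the optimal ratio for vanishing decomposable probabilities. The proofs are short and use no numerical optimization.
\end{abstract}

\section{Introduction}

An instance of online matching with stochastic rewards is a bipartite graph $G=(I,T,E)$. The \emph{resources} $i\in I$ and their weights $r_i>0$ are given at the start. The \emph{arrivals} $t\in T$ appear one by one, each with its edges and their success probabilities $p_{it}>0$. On seeing $t$, the algorithm may make one \emph{attempt} on an available neighbor $i$. The attempt succeeds independently with probability $p_{it}$, in which case the algorithm earns $r_i$ and $i$ becomes unavailable. After a failure, $i$ stays available and $t$ is lost. The instance is fixed before any random choice is made.

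Mehta and Panigrahi \cite{MP12}, who introduced the problem, compare online algorithms with the linear program
\[
\lp(G)=\max_{x\ge 0}\Big\{\sum_{(i,t)\in E} r_ip_{it}x_{it}\ :\ \sum_t p_{it}x_{it}\le 1\ \ \forall i\in I,\quad \sum_i x_{it}\le 1\ \ \forall t\in T\Big\}.
\]
Its value bounds the expected reward of every policy, online or offline, that learns the outcome of an edge only by attempting it. If $\mathcal A(G)$ is the expected reward of an online algorithm $\mathcal A$, then the competitive ratio of $\mathcal A$ on a class of instances is
\[
\inf_G \frac{\mathcal A(G)}{\lp(G)}.
\]
Our goal is to find the best possible ratio for the class studied in \cite{MP12}, where all edges have the same probability.

\medskip
\textbf{Previous work:} When every probability is $1$, the optimal ratio is $1-1/e$. It is attained by Ranking \cite{KVV90} and, with vertex weights, by Perturbed Greedy \cite{AGKM11}. For arbitrary probabilities, the greedy algorithm is $1/2$ competitive \cite{GNR14,MWZ15}.

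For identical probabilities, \cite{MP12} proved a ratio of $0.534$ for Ranking. They also proved $0.567$ for Stochastic Balance, which attempts the neighbor with the fewest failures, when the probability tends to zero. Huang and Zhang \cite{HZ20} improved the second bound to $0.576$, and Huang et al.\ \cite{HJS23} improved the first to $0.572$. For unequal vanishing probabilities, \cite{MWZ15} obtained $0.534$ and \cite{HZ20} obtained $0.572$. On the negative side, \cite{MP12} showed that no algorithm beats $0.621$. Machine-aided searches for hard instances lowered this to $0.597$ \cite{ZSZ24} and later to $0.594$ (see the account in \cite[Section 1.3]{Udw26}).

A parallel line of work uses a weaker benchmark, the best adaptive offline policy. Against it, Perturbed Greedy has the optimal ratio $1-1/e$ for identical probabilities and, more generally, for decomposable probabilities $p_{it}=p_ip_t$ \cite{GU23}. Udwani \cite{Udw24} explained this by a reduction to deterministic rewards, and recently beat $1/2$ for arbitrary probabilities \cite{Udw26}. The reduction gives each resource a random budget and subjects the offline policy to the same budgets. The LP always has the full expected budget, so these results do not transfer to it, and the original question has remained open.

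\medskip
\textbf{Our contributions:} We show that the optimal ratio for identical probabilities is
\[
\Gamma=1-(1-1/e)\,e^{-(e-2)/(e-1)}=0.5838\ldots
\]
The lower bound comes from Algorithm~\ref{alg}, and holds whenever the probability of an edge depends only on its resource. The upper bound holds even with unit weights. We also extend the result to vanishing decomposable probabilities.

\begin{algorithm}[t]
\caption{Capped Perturbed Greedy, for probabilities $p_{it}=p_i$}\label{alg}
\begin{algorithmic}[1]
\For{each resource $i$, independently}
\State with probability $q=e(e-2)/(e-1)^2$, call $i$ \emph{boosted}
\If{$i$ is boosted}
\State draw $y_i\in(1/e,\Gamma]$ with density proportional to $1/(1-y)$
\State independently draw a cap $c_i$ from two consecutive integers with $\E[(1-p_i)^{c_i}]=1/e$
\Else
\State set $y_i=1/e$ and $c_i=0$
\EndIf
\EndFor
\For{each arrival $t$}
\State each available neighbor $i$ bids $r_ip_iy_i$ if it has had fewer than $c_i$ attempts,
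\Statex \hspace{\algorithmicindent}and $r_ip_i/e$ otherwise
\State attempt the highest bidder, breaking ties by a fixed order of the resources
\EndFor
\end{algorithmic}
\end{algorithm}

The algorithm uses random priorities, as Ranking does, and reacts to failures, as Stochastic Balance does. To see why both help, note that the LP can exhaust a resource with one unit of load, while that load gives an algorithm only about a $1-1/e$ chance of success. We therefore make high bids denser than in Perturbed Greedy, by a factor of $1/(1-1/e)$. On its own, this would use up too many resources when load is plentiful. The cap prevents that, because a boosted resource survives its high bids with probability at least $1/e$.

The main difficulty is that early failures on a resource spare its competitors, which may then outbid it once it has been demoted. We show that such blocking must build up gradually, by at most one arrival per attempt. It therefore raises the dual variables of the arrivals also on sample paths where the resource succeeds early, and this gain is exactly enough.

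We start from the reduction of \cite{Udw24} and the randomized primal--dual method of \cite{DJK13}. Amortizing the dual constraints over a set of neighbors, and controlling that set by alternating paths, are ideas from \cite{HZ20,HJS23}. A positive floor on the bids is also used, for a different purpose, in \cite{Udw26}.

\section{Preliminaries}

\textbf{Special cases:} We consider three classes of instances.
\begin{itemize}
\item \textbf{Identical probabilities:} $p_{it}=p$ on every edge.
\item \textbf{Resource-dependent probabilities:} $p_{it}=p_i$ on every edge.
\item \textbf{Decomposable probabilities:} $p_{it}=p_ip_t$ on every edge, where $p_i,p_t\in(0,1]$ and the algorithm is given the factors $p_i$ along with the weights.
\end{itemize}
The optimal ratio of a class for \emph{vanishing} probabilities is the limit, as $\varepsilon\to0$, of its optimal ratio on instances with $p_{it}\le\varepsilon$ on every edge.

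\medskip
\textbf{Parameters of the algorithm:} We write $\alg$ for Algorithm~\ref{alg}, set $\rho_i=1-p_i$, and use the convention $0^0=1$. Let $c_i^-$ be the largest integer $c\ge0$ with $\rho_i^c\ge1/e$. The cap of a boosted resource has the unique distribution on $\{c_i^-,c_i^-+1\}$ with $\E[\rho_i^{c_i}]=1/e$. The definition of $\Gamma$ gives
\[
\int_{1/e}^{\Gamma}\frac{dy}{1-y}=\frac{e-2}{e-1}=(1-1/e)\,q .
\]
So $y_i$ has an atom of mass $1-q=1/(e-1)^2$ at $1/e$, and on $(1/e,\Gamma]$ it has the unconditional density
\begin{equation}\label{density}
f(y)=\frac{1}{(1-1/e)(1-y)} .
\end{equation}
The bid of $i$ for its $k$-th attempt is $r_ip_i\tau_{ik}$, where $\tau_{ik}=y_i$ for $k\le c_i$ and $\tau_{ik}=1/e$ for $k>c_i$. The numbers $\tau_{ik}$ lie in $[1/e,\Gamma]$ and do not increase with $k$.

\medskip
\textbf{Reduction to deterministic rewards:} We use the following known description of resource-dependent probabilities. It holds because every attempt on $i$ succeeds with probability $p_i$, whatever the past.

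\begin{lemma}[\cite{MP12,Udw24}]\label{budget}
Let $(K_i)_{i\in I}$ be independent positive integers with $\Pr[K_i\ge k]=\rho_i^{k-1}$, independent of the algorithm's own randomness. Letting the $k$-th attempt on $i$ succeed exactly when $k=K_i$ generates the correct distribution of outcomes. The expected reward of an online algorithm is $\sum_i r_ip_i\,\E[\text{number of attempts on }i]$.
\end{lemma}

Given all the $y_i$, $c_i$ and $K_i$, the run of $\alg$ is thus a deterministic greedy matching. Resource $i$ has \emph{copies} $(i,1),\dots,(i,K_i)$, each adjacent to the neighbors of $i$, and copy $(i,k)$ bids $r_ip_i\tau_{ik}$. Order the copies by decreasing bid, breaking ties first by resource and then by increasing $k$. Each arrival takes its first free adjacent copy. In particular, the copies of a resource are taken in order.

\medskip
\textbf{Prices:} The \emph{price} $\pi_t$ of an arrival is the bid of the copy it takes, or $0$ if it takes none. The next lemma is the usual alternating path property of greedy matching \cite{KVV90,BM08}, stated in terms of prices.

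\begin{lemma}\label{path}
Suppose that adding one copy changes the prices from $\pi$ to $\pi'$. Then $\pi'_t\ge\pi_t$ for all $t$. For each $u>0$, at most one arrival satisfies $\pi_t<u\le\pi'_t$.
\end{lemma}

\begin{proof}
We claim that before each arrival, the free copies of the new run are those of the old run together with at most one \emph{spare} copy. Initially the spare is the added copy. An arrival that does not take the spare in the new run makes the same choice in both runs. If it does take the spare, there are two cases. In the old run it may take a copy later in the order, which becomes the new spare. Otherwise it takes nothing there, and no spare remains. This proves the claim.

Let $t_1<t_2<\cdots$ be the arrivals that take a spare. No other price changes, and $\pi'_{t_j}\ge\pi_{t_j}=\pi'_{t_{j+1}}$, where the equality applies whenever $t_{j+1}$ exists. Hence the intervals $(\pi_{t_j},\pi'_{t_j}]$ are disjoint.
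\end{proof}

\section{Main Results}

\begin{theorem}\label{main}
For every vertex-weighted instance $G$ with resource-dependent probabilities, $\alg(G)\ge\Gamma\cdot\lp(G)$.
\end{theorem}

We prove this in Section~\ref{sec:identical}. Theorem~\ref{decomp} extends it to small decomposable probabilities, and Theorem~\ref{upper} gives the matching upper bound. Together they imply the following.

\begin{corollary}
With or without vertex weights, the optimal competitive ratio is exactly $\Gamma$ for identical probabilities and for resource-dependent probabilities, whether or not they are vanishing. It is also exactly $\Gamma$ for vanishing decomposable probabilities.
\end{corollary}

\subsection{Identical and Resource-Dependent Probabilities ($p_{it}=p_i$)}\label{sec:identical}

We split the expected reward $r_ip_i$ of each attempt into two parts. The arrival receives its price, and the resource receives the rest. The total received by resource $i$ is
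\[
\beta_i=r_ip_i\sum_{k\,:\,(i,k)\text{ is taken}}(1-\tau_{ik}).
\]
By Lemma~\ref{budget}, $\alg(G)=\E[\sum_i\beta_i+\sum_t\pi_t]$. The theorem follows from an inequality for a single resource.

\begin{lemma}\label{key}
Fix a resource $i$ and numbers $x_t\in[0,1]$, indexed by its neighbors, with $p_i\sum_tx_t\le1$. Then
\[
\E\Big[\beta_i+\sum_tx_t\pi_t\Big]\ \ge\ \Gamma\,r_ip_i\sum_tx_t .
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $x$ be an optimal LP solution. Prices are nonnegative and $\sum_ix_{it}\le1$, so
\[
\alg(G)\ge\sum_i\E\Big[\beta_i+\sum_tx_{it}\pi_t\Big]\ge\Gamma\sum_{(i,t)\in E}r_ip_ix_{it}=\Gamma\cdot\lp(G).\qedhere
\]
\end{proof}

The proof of Lemma~\ref{key} needs two elementary inequalities. The first measures the gain from price increases that are spread over several attempts.

\begin{lemma}\label{spread}
Let $p\in(0,1]$, $\rho=1-p$ and $d_1,\dots,d_L\in[0,1]$. Then
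\[
\sum_{k=1}^Lp\rho^{k-1}d_k\ \ge\ \rho^L\big(e^{p(d_1+\cdots+d_L)}-1\big).
\]
\end{lemma}

\begin{proof}
We use induction on $L$. The case $L=0$ is trivial. For $L\ge1$, put $D=e^{p(d_2+\cdots+d_L)}$. The hypothesis for $d_2,\dots,d_L$ shows that the left side is at least $pd_1+\rho^L(D-1)$. Since $\rho\le e^{-p}$, we have $\rho^{L-1}D\le1$ and $\rho\le e^{-pd_1}$. Therefore
\[
pd_1\ge1-e^{-pd_1}\ge\rho^LD\,(e^{pd_1}-1).
\]
The left side is thus at least $\rho^L(De^{pd_1}-1)$, as required.
\end{proof}

\begin{lemma}\label{scalar}
For every $n\in[0,1]$,
\[
q\,\frac{e^n-1}{e}+(1-q)\,(e-e^{1-n})\ \ge\ n .
\]
\end{lemma}

\begin{proof}
After multiplying by $(e-1)^2$, the claim is that
\[
F(n)=(e-2)(e^n-1)+e-e^{1-n}-(e-1)^2n
\]
is nonnegative. We have $F(0)=F(1)=0$ and
\[
F'(n)=e^{-n}\,\big(1-(e-2)e^n\big)\,(e-e^n).
\]
On $[0,1]$ the last factor is nonnegative, and the middle factor changes sign once, from positive to negative. So $F$ first increases and then decreases, which gives $F\ge0$.
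\end{proof}

\begin{proof}[Proof of Lemma~\ref{key}]
Fix $y_j,c_j,K_j$ for all $j\ne i$. We prove the inequality conditional on these values, and drop the subscript $i$. Sums over $t$ range over the neighbors of $i$.

\medskip
\emph{Step 1: Adding the copies one at a time.}
For now, also fix $y$ and $c$. Let \emph{run $k$} be the greedy run in which $i$ has exactly $k$ copies, and write the price of $t$ in that run as $rp\,a_t^k$. The actual run is run $K$. For $u>0$ and $k\ge1$, define
\[
n(u)=p\sum_tx_t\,\one[a^0_t<u],\qquad d_k(u)=\sum_tx_t\,\one[a^{k-1}_t<u\le a^k_t].
\]
Then $n(u)\in[0,1]$, and $n(u)$ does not depend on $y$ or $c$. By Lemma~\ref{path}, $a_t^k$ is nondecreasing in $k$ and $d_k(u)\in[0,1]$.

Let $L\le|T|$ be the number of copies of $i$ taken in run $|T|+1$. Run $k$ agrees with that run until copy $k+1$ would be taken. It therefore takes exactly $\min\{k,L\}$ copies of $i$, and all runs with $k\ge L$ have the same prices.

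In run $|T|+1$, copy $L+1$ stays free throughout. Hence $a^L_t\ge\tau_{L+1}$ for every neighbor $t$. So if $a_t^0<u\le\tau_{L+1}$, the sequence $a_t^0,\dots,a_t^L$ crosses $u$ exactly once. This gives
\begin{equation}\label{cross}
n(u)=p\sum_{k=1}^Ld_k(u)\le pL\qquad\text{for all }0<u\le\tau_{L+1}.
\end{equation}
In particular, \eqref{cross} holds for all $u\in(0,1/e]$.

\medskip
\emph{Step 2: Averaging over $K$.}
Copy $k$ exists with probability $\rho^{k-1}$. With $J=\min\{L,c\}$, we get
\[
\frac{\E_K[\beta]}{r}=\sum_{k=1}^Lp\rho^{k-1}(1-\tau_k)=(1-y)(1-\rho^J)+(1-1/e)(\rho^J-\rho^L).
\]
Next, $\sum_tx_t(a^k_t-a^{k-1}_t)=\int_0^\infty d_k(u)\,du$. By Lemma~\ref{spread} and \eqref{cross},
\begin{align*}
\frac1r\,\E_K\Big[\sum_tx_t\pi_t\Big]
&=p\sum_tx_ta^0_t+\int_0^\infty\sum_{k=1}^Lp\rho^{k-1}d_k(u)\,du\\
&\ge p\sum_tx_ta^0_t+\int_0^{1/e}\rho^L\big(e^{n(u)}-1\big)\,du .
\end{align*}
We add these two bounds and write $1-1/e=\int_0^{1/e}(e-1)\,du$. The result is
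\begin{equation}\label{split}
\frac1r\,\E_K\Big[\beta+\sum_tx_t\pi_t\Big]\ \ge\ p\sum_tx_ta^0_t+(1-y)(1-\rho^J)+\int_0^{1/e}H(u)\,du,
\end{equation}
where
\[
H(u)=(e-1)(\rho^J-\rho^L)+\rho^L\big(e^{n(u)}-1\big).
\]
We now average the last two terms of \eqref{split} over $y$ and $c$. Note that $L$ and $J$ may depend on both.

\medskip
\emph{Step 3: Levels above $1/e$.}
Condition on $i$ being boosted with a given value $y$, and let $N=\lceil n(y)/p\rceil$. If $L<c$, then $\tau_{L+1}=y$, and \eqref{cross} gives $L\ge N$. So $J\ge\min\{c,N\}$ for both values of $c$.

If $N\le c^-$, then $J\ge N$, and concavity gives
\[
1-\rho^J\ge1-e^{-n(y)}\ge(1-1/e)\,n(y).
\]
If $N>c^-$, then $J=c$, and the choice of the cap gives
\[
\E_c[1-\rho^J]=1-1/e\ge(1-1/e)\,n(y).
\]
When $i$ is not boosted, $J=0$ and the term $(1-y)(1-\rho^J)$ vanishes. By \eqref{density},
\begin{equation}\label{high}
\E\big[(1-y)(1-\rho^J)\big]\ge\int_{1/e}^\Gamma f(y)\,(1-y)(1-1/e)\,n(y)\,dy=\int_{1/e}^\Gamma n(u)\,du .
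\end{equation}

\medskip
\emph{Step 4: Levels up to $1/e$.}
Fix $u\in(0,1/e]$ and write $n=n(u)$. Suppose first that $i$ is boosted. Since $e-1\ge e^n-1$ and $\rho^J\ge\rho^L$,
\[
H(u)\ge\rho^J(e^n-1)\ge\rho^c(e^n-1).
\]
The right side has conditional expectation $(e^n-1)/e$.

Suppose next that $i$ is not boosted. Then $J=0$, and \eqref{cross} gives $\rho^L\le e^{-pL}\le e^{-n}$. Hence
\[
H(u)=(e-1)-\rho^L(e-e^n)\ge e-e^{1-n}.
\]
The two cases have probabilities $q$ and $1-q$, so Lemma~\ref{scalar} yields
\begin{equation}\label{low}
\E[H(u)]\ge n(u).
\end{equation}

Finally, we substitute \eqref{high} and \eqref{low} into \eqref{split}:
\[
\frac1r\,\E\Big[\beta+\sum_tx_t\pi_t\Big]\ge p\sum_tx_ta^0_t+\int_0^\Gamma n(u)\,du
=p\sum_tx_t\max\{a^0_t,\Gamma\}\ge\Gamma\,p\sum_tx_t .\qedhere
\]
\end{proof}

\subsection{Decomposable Probabilities ($p_{it}=p_ip_t$)}

\begin{theorem}\label{decomp}
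For every $\delta\in(0,1)$ there is an online algorithm whose expected reward, on every vertex-weighted instance $G$ with decomposable probabilities, is at least
\[
\frac{1-\sqrt\delta}{1+2\varepsilon}\;\Gamma\cdot\lp(G),\qquad\text{where }\varepsilon=\max_{(i,t)\in E}p_{it}.
\]
\end{theorem}

The reduction in \cite{Udw24} keeps each arrival $t$ with probability $p_t$. This preserves the reward of Perturbed Greedy, but it can reduce the LP value by a constant factor. We avoid that loss by cutting the arrivals into small pieces. A reduction with a similar purpose, from fractional to integral algorithms, appears in \cite{HZ20}.

Define a random instance $G_\delta$ with the same resources and weights, in which resource $i$ has probability $\delta p_i$. Each arrival $t$ is replaced by a \emph{block} of $N_t$ consecutive arrivals, all with the neighbors of $t$. The numbers $N_t\in\{\lfloor p_t/\delta\rfloor,\lceil p_t/\delta\rceil\}$ are independent, with $\E[N_t]=p_t/\delta$.

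\begin{lemma}\label{lpvalue}
$\E[\lp(G_\delta)]\ge(1-\sqrt\delta)\,\lp(G)$.
\end{lemma}

\begin{proof}
Let $x$ be optimal for $G$, and give every arrival of block $t$ the values $(x_{it})_i$. The load on $i$ is $W_i=\delta p_i\sum_tN_tx_{it}$, with mean $m_i=\sum_tp_{it}x_{it}\le1$. Since $\mathrm{Var}(N_t)\le p_t/\delta$, we have $\mathrm{Var}(W_i)\le\delta m_i$. Dividing the variables of each resource $i$ by $\max\{1,W_i\}$ gives a feasible solution of value $\sum_ir_i\min\{1,W_i\}$.

Let $\eta=\sqrt\delta/2$. If $W_i>1$, then
\[
W_i-1\le W_i-m_i\le\eta+\frac{(W_i-m_i)^2}{4\eta}\le\eta W_i+\frac{(W_i-m_i)^2}{4\eta}.
\]
The last expression is always nonnegative, and its mean is at most $\sqrt\delta\,m_i$. Hence $\E[\min\{1,W_i\}]\ge(1-\sqrt\delta)\,m_i$. Multiplying by $r_i$ and summing proves the lemma.
\end{proof}

\begin{lemma}\label{simulate}
There is an online algorithm that earns at least $\E[\alg(G_\delta)]/(1+2\varepsilon)$ in expectation on $G$.
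\end{lemma}

\begin{proof}
The algorithm simulates a run of $\alg$ on $G_\delta$, one block at a time. We maintain two properties: the simulated run has the correct distribution, and every resource available in the simulation is available in reality.

When $t$ arrives, condition on the simulation so far, and consider the distribution of block $t$, including its length. Let $A_i$ be the event that the first success of the block is on $i$. Let $M_i$ count the attempts on $i$ up to and including the first success of the block, or in the whole block if there is no success. Each attempt on $i$ succeeds with probability $\delta p_i$, so $\Pr[A_i]=\delta p_i\,\E[M_i]$. Since $\sum_iM_i\le N_t$,
\[
\sum_{i\,:\,(i,t)\in E}\frac{\Pr[A_i]}{p_{it}}\le\frac{\delta\,\E[N_t]}{p_t}=1 .
\]
The real algorithm attempts $i$ with probability $\Pr[A_i]/p_{it}$, and makes no attempt with the remaining probability. This is allowed, because $\Pr[A_i]>0$ only if $i$ is available. A real success on $i$ then has probability exactly $\Pr[A_i]$. After such a success, the algorithm samples the block conditional on $A_i$. If there is no real success, it samples the block conditional on having no success. Both properties are preserved.

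The real algorithm thus collects the reward of the first success in every block. It remains to bound the rewards of later successes. The arrivals of a block have the same neighbors, so the winning bid never increases within a block. If the first success is on $i$, any later attempt in the block is therefore on a resource $j$ with $r_jp_j/e\le\Gamma r_ip_i$. Its expected reward is $\delta p_jr_j\le e\Gamma\,\delta p_ir_i$. There are at most $N_t-1\le p_t/\delta$ such attempts. As $e\Gamma<2$, their total expected reward is at most $2p_ip_tr_i\le2\varepsilon r_i$. So the expected simulated reward is at most $1+2\varepsilon$ times the expected real reward.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{decomp}]
Every realization of $G_\delta$ has resource-dependent probabilities, so $\alg(G_\delta)\ge\Gamma\cdot\lp(G_\delta)$ by Theorem~\ref{main}. Now apply Lemmas~\ref{lpvalue} and~\ref{simulate}.
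\end{proof}

\subsection{Upper Bound for Identical Probabilities}

\begin{theorem}\label{upper}
Let $k\ge1$ be an integer and $\sigma=1-(1-1/k)^k$. On instances with unit weights and identical probabilities $1/k$, no randomized online algorithm has a competitive ratio larger than
\[
\Gamma_k=1-\sigma\,e^{1/\sigma-2}.
\]
Moreover, $\Gamma_k\to\Gamma$ as $k\to\infty$.
\end{theorem}

The hard instance starts as the triangular graph of \cite{KVV90}, which exploits uncertainty about future arrivals. It ends with disjoint stars, which exploit the randomness of the rewards.

\medskip
\textbf{Hard instance:} Fix integers $n>m\ge1$, and place $n$ resources in a hidden, uniformly random order. For $j=1,\dots,n-m$, phase $j$ consists of $k$ arrivals adjacent to the resources in positions $j,\dots,n$. After these phases, each of the last $m$ resources receives $k$ arrivals adjacent only to it.

\begin{proof}[Proof of Theorem~\ref{upper}]
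Assign phase $j$ to the resource in position $j$, and each final arrival to its only neighbor. This shows that the LP value is $n$ for every order.

Fix an online algorithm, and let $s_j$ be its expected number of successes in phase $j$. The phase allows at most $k$ attempts, so $s_j\le1$. Given everything up to the end of phase $j$, the order of the resources in positions $j,\dots,n$ is still uniform. A resource used up in phase $j$ is therefore among the last $m$ with probability $m/(n-j+1)$. So the expected number of the last $m$ resources that are available after all the phases is
\[
m-\sum_{j=1}^{n-m}\frac{s_j\,m}{n-j+1}.
\]
Each of these later succeeds with probability at most $\sigma$. The expected reward is thus at most
\[
\sigma m+\sum_{j=1}^{n-m}s_j\Big(1-\frac{\sigma m}{n-j+1}\Big)
\ \le\ n-m+\sigma m\Big(1-\sum_{l=m+1}^{n}\frac1l\Big),
\]
where we used that the coefficient of each $s_j$ is positive. Some fixed order satisfies the same bound.

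Let $z=e^{1/\sigma-2}$, which is less than $1$ because $\sigma>1/2$. Divide the bound by $n$, and let $n\to\infty$ with $m/n\to z$. The limit is
\[
1-z+\sigma z\,(1+\ln z)=1-\sigma z=\Gamma_k .
\]
As $k\to\infty$, we have $\sigma\to1-1/e$ and $1/\sigma-2\to-(e-2)/(e-1)$. Hence $\Gamma_k\to\Gamma$.
\end{proof}

\textbf{Remarks:} For $k=1$, the theorem gives the classical bound $1-1/e$. The LP solution in the proof is integral. So $\Gamma$ is also the optimal ratio against the integral budgeted allocation optimum and against the configuration LP of \cite{HZ20}, both of which are at most $\lp(G)$.

\section{Conclusion}

We determined the optimal competitive ratio for the problem of Mehta and Panigrahi with identical probabilities. The same constant $\Gamma=0.5838\ldots$ is optimal with vertex weights, with resource-dependent probabilities, and with vanishing decomposable probabilities. An optimal algorithm needs only one random priority and one demotion per resource.

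Two questions remain. First, $\Gamma$ is the worst case over the common probability. For a fixed probability $1/k$ with $k\ge2$, our results only place the optimal ratio in $[\Gamma,\Gamma_k]$. Second, our upper bound applies to arbitrary probabilities, but our algorithmic guarantee does not. In that setting the resources have no common order across arrivals, so Lemma~\ref{path} is unavailable. We do not know whether $\Gamma$ can still be attained there.

\end{document}
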